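# Wild Hyperbolic Sets and Elliptic Islands in the Restricted Three-Body Problem for All Small Mass Ratios

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the planar circular restricted three-body problem on a level of the Jacobi integral, with the mass ratio $\mu$ as parameter. For every level outside a discrete set, we prove that the system lies in the Newhouse domain for *all* $\mu$ in an interval $(0,\mu_0)$. Earlier results gave only unspecified open sets of parameters. For a residual subset of this whole interval, the oscillatory motions have full Hausdorff dimension and elliptic islands accumulate on an unbounded homoclinic class. On the levels where parabolic orbits cross the orbit of the small primary, these islands become dense in the planet-crossing region as $\mu\to0$, and stable periodic orbits follow any prescribed chain of close encounters.

## 1 Introduction

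The planar circular restricted three-body problem describes a body of zero mass, the *comet*, attracted by two bodies of masses $1-\mu$ and $\mu$, the *Sun* and *Jupiter*, which turn on circles around their center of mass. In the rotating frame the system is autonomous. The difference $J$ between the angular momentum and the energy of the comet is conserved, $2J$ being Jacobi's constant. The motion on a level of $J$ is thus described by an area-preserving map, which is integrable for $\mu=0$.

For $\mu>0$ regular and chaotic motions coexist. A particularly intricate form of coexistence was found by Newhouse [19]. A basic set is *wild* if its stable and unstable laminations have tangencies that no small perturbation removes. The maps with such a set form the *Newhouse domain*. A conservative family unfolding a homoclinic tangency crosses this domain, and acquires infinitely many elliptic islands (Duarte [9]) and hyperbolic sets of almost full dimension (Gorodetski [11]). These general theorems give small parameter intervals whose position is unknown. For the standard map much more is true: Duarte [8] showed that it is wild for every large parameter.

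In the three-body problem the subject is tied to the *oscillatory* motions, those whose distance $r$ to the origin satisfies $\limsup r=\infty$ and $\liminf r<\infty$ in both time directions. Their existence in the circular problem is due to Llibre and Simó [15] for small $\mu$, and to Guardia, Martín and Seara [14] for all $\mu$. Kolmogorov conjectured that they have measure zero (see [1]).

Gorodetski and Kaloshin [12] showed that they have maximal Hausdorff dimension on a level, for a residual subset of some open set of mass ratios. Garrido, Martín and Paradela [10] developed the theory of homoclinic bifurcations for the parabolic orbit at infinity. They obtained Newhouse domains of mass ratios in which, generically, its homoclinic class has maximal dimension and is accumulated by elliptic orbits. Baldomá, Giralt and Guardia [3] found Newhouse domains of energies near the Lagrange point $L_3$. All these domains come from unfolding individual tangencies. As far as we know, it has remained open, on every level, whether the Newhouse domain contains all small mass ratios. We prove that it does, on every level outside a discrete set.

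We use the mechanism found by Batista, Dias Carneiro and Oliffson Kamphorst [4] in annular billiards with a small obstacle. There the symmetric, or *normal*, periodic orbits are strongly hyperbolic and their invariant manifolds converge to explicit lines. Reversibility turns a tangency with the symmetry line into a homoclinic tangency. A tangency which is degenerate in the limit becomes quadratic, because the true manifold is slightly displaced from its limit line.

Here the obstacle is Jupiter. Applied directly, this mechanism would again give only small intervals of $\mu$. We apply it instead to the limit dynamics of comets whose period is about $N$ times that of Jupiter. This limit depends on $\mu$ only through $K=3\mu N^{5/3}$. One small Newhouse interval of values of $K$ then gives one interval of masses for each large even $N$, and these intervals overlap.

**Theorem 1.** *There is a closed discrete set $\mathcal J\subset\mathbb R$ such that each $J\notin\mathcal J$ has a $\mu_0>0$ with the following property. The interval $(0,\mu_0)$ is covered by countably many open intervals, over each of which the level $J$ carries a continuous family of hyperbolic periodic orbits $O_\mu$ such that*

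1. *for every $\mu$, the orbit $O_\mu$ belongs to a wild basic set;*
2. *for a dense set of $\mu$, it has a quadratic homoclinic tangency unfolding generically with $\mu$.*

The set $\mathcal J$ has four points in $[-\sqrt2,\sqrt2]$. Let $H_\mu$ be the homoclinic class of $O_\mu$, that is, the closure of its transverse homoclinic orbits. An elliptic periodic orbit is *generic* if it has no resonance of order at most four and its first Birkhoff coefficient is nonzero. Such an orbit is stable and is surrounded by an island of invariant tori.

**Theorem 2.** *Let $J\notin\mathcal J$ and let $\mu_0$ be small enough. Then $H_\mu$ is unbounded for every $\mu\in(0,\mu_0)$. There is a residual set $\mathcal R\subset(0,\mu_0)$ such that, for $\mu\in\mathcal R$, the class $H_\mu$ lies in the closure of the generic elliptic periodic orbits, and the oscillatory motions on the level $J$ have Hausdorff dimension $3$.*

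For $|J|<\sqrt2$ we can say where the islands go. Let $X_J$ be the set of states on the level $J$, for $\mu=0$, whose Kepler orbit is a nondegenerate ellipse crossing the orbit of Jupiter transversally. A *collision arc* is a solution on this level, for $\mu=0$, which leaves Jupiter and returns to it without meeting a primary in between. It is *transverse* if the signed miss distance at the return has nonzero derivative with respect to the direction of departure. A *chain* is a finite sequence of transverse arcs, each leaving in a direction not parallel to that in which the previous one arrives. Directions are measured in the rotating frame.

Orbits following chains go back to Poincaré's solutions of the second species. Those constructed by Bolotin and MacKay [5] are strongly hyperbolic; see also the recent work of Guardia, Lamas and Seara [13]. We obtain stable ones.

**Theorem 3.** *Let $|J|<\sqrt2$, $J\notin\mathcal J$. Fix a chain, a compact set $Z\subset X_J$ and $\varepsilon>0$. For all sufficiently small $\mu$, an orbit of $H_\mu$ has a segment following the chain within $\varepsilon$, and every point of $Z$ is within $\varepsilon$ of $H_\mu$. For an open and dense set of these $\mu$, both statements also hold for the generic elliptic periodic orbits in place of $H_\mu$.*

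We have no estimate of $\mu_0$, and we do not know whether $\mathcal R$ has positive measure. Kolmogorov's conjecture remains open. We also have no bound on the periods in Theorem 3, so we do not claim that these orbits converge to a periodic chain.

The paper is organized as follows. Section 2 presents the return map and the results we quote. Section 3 finds the limit map, and Section 4 its normal points and tangencies. Theorems 1, 2 and 3 are proved in Sections 5, 6 and 7.

## 2 Preliminaries

Place the Sun at $-\mu e^{it}$, Jupiter at $(1-\mu)e^{it}$ and the comet at $re^{i\theta}$, and put $\phi=\theta-t$. The force function is
$$U=\frac{1-\mu}{|re^{i\phi}+\mu|}+\frac{\mu}{|re^{i\phi}-1+\mu|}=\frac1r+\mu V(r,\phi,\mu).$$
The function $V$ is even in $\phi$, and for $\mu=0$ it equals
$$V_0=\frac1{|re^{i\phi}-1|}-\frac1r-\frac{\cos\phi}{r^2}.$$
With $u=1/r$, the quotient $V/u^3$ is holomorphic and bounded for $|u|<1/3$, $|\operatorname{Im}\phi|<1/2$, $|\mu|<1/10$. Let
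$$p=\dot r,\qquad G=r^2\dot\theta,\qquad E=\tfrac12p^2+\tfrac12G^2u^2-U .$$
Then $\dot E=\dot G=\mu\,\partial_\phi V$ and $J=G-E$. We fix $J\ne0$.

Let $\Sigma$ be the set of apocenters on the level $J$ with $r$ large and $|E|$ small. It is transverse to the flow, and it has coordinates
$$s=\frac12-\frac{\phi}{2\pi}\in\mathbb R/\mathbb Z,\qquad E<0 .$$
We also write $y=(-2E)^{-3/2}$, so that $2\pi y$ is the Kepler period. The return map $T$ is analytic on an open subset of $\Sigma$ and preserves $ds\wedge dE$. The flow is reversed by $R:(\phi,p)\mapsto(-\phi,-p)$. On $\Sigma$ we have $R(s,E)=(-s,E)$ and $T^{-1}=RTR$. The *symmetry lines* are given by $s\in\frac12\mathbb Z$.

By a *generic tangency* we mean a quadratic homoclinic tangency at which the two manifolds move with nonzero relative speed as the parameter varies. We quote two results about a $C^\infty$ family $f_a$ of area-preserving surface maps, with a saddle $O_a$ having a generic tangency at $a_0$. Both are local: the maps need only be defined near the saddle and the orbit of tangency.

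**Theorem 2.1** (Duarte [9]). *Arbitrarily close to $a_0$ there is an open interval $\Delta$ over which $O_a$ belongs to a stably wild basic set. That is, for every area-preserving family sufficiently $C^\infty$-close to $f_a$ and every $a\in\Delta$, the laminations of the continuation of this set have a generic tangency. In particular, the continuation of the saddle has generic tangencies for a dense subset of $\Delta$.*

Stability under perturbation of the family is essential for us. It comes from the gap lemma, since the thicknesses of the laminations, their relative curvature and their relative speed vary continuously with the family.

**Theorem 2.2** (Duarte [9], Gorodetski [11]). *For every $\delta>0$, each of the following holds on an open set of parameters accumulating at $a_0$:*

1. *there is a generic elliptic periodic point within $\delta$ of $O_a$;*
2. *$O_a$ belongs to a basic set of Hausdorff dimension greater than $2-\delta$.*

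We also use a classical fact (compare [7]).

**Lemma 2.3.** *Let a saddle of an analytic area-preserving map have a transverse homoclinic point. Then every point where its invariant manifolds meet with finite odd multiplicity belongs to its homoclinic class.*

**Proof.** Iterate the point back into the local unstable manifold and use Moser's normal form [17]. The forward images of an arc of $W^u$ transverse to $W^s$ are graphs over the local unstable manifold, with heights comparable to some $h_n\to0$ and slopes $O(h_n)$. A curve crossing that manifold with odd multiplicity $j$ reaches these heights, on either side, with slope comparable to $h_n^{1-1/j}$. So it meets the graphs transversally for large $n$. ∎

## 3 Finding the limit dynamics: the Kepler Map

In this section we show that a rescaling of $T$ converges to the *Kepler map*, introduced on physical grounds by Petrosky [20] and by Chirikov and Vecheslavov [6].

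The parabolic Kepler motion with angular momentum $J$ is
$$r_J=\tfrac12J^2(1+\tau^2),\qquad \theta_J=2\arctan\tau,\qquad t=\tfrac12J^3(\tau+\tau^3/3).\tag{3.1}$$
The *parabola of phase $x$* is the solution $r=r_J(t)$, $\phi=\theta_J(t)-t-2\pi x$. We call $x$ a *collision phase* if this solution meets Jupiter. For the other phases we integrate along it and define
$$k_-(x)=\int_{-\infty}^0\partial_\phi V_0\,dt,\qquad k(x)=\int_{-\infty}^{\infty}\partial_\phi V_0\,dt=k_-(x)-k_-(-x).$$
The function $k$ is odd, $1$-periodic and analytic off the collision phases. The Kepler map $F_K$ acts on $\mathbb R/\mathbb Z\times\mathbb R$ by
$$x=s+v/2,\qquad v'=v+Kk(x),\qquad s'=x+v'/2 .$$
For an even integer $N$, let $T_{N,K}$ be the map $T$ written with
$$\mu=\frac{K}{3N^{5/3}},\qquad E=-\frac1{2N^{2/3}}+\frac{v}{3N^{5/3}} .\tag{3.2}$$
It preserves $ds\wedge dv$, and $y=N+v+O(1/N)$.

**Proposition 3.1.** *As $N\to\infty$, $T_{N,K}(s,v)$ converges to $F_K(s,v)$, with all derivatives in $(s,v,K)$, on every compact set where $K>0$ and $s+v/2$ is not a collision phase.*

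We first describe $k$ and define $\mathcal J$.

**Lemma 3.2.** *There is a closed discrete set $\mathcal J$, with four points in $[-\sqrt2,\sqrt2]$, such that the following holds for $J\notin\mathcal J$.*

1. *If $|J|>\sqrt2$, there are no collision phases and $k\not\equiv0$.*
2. *If $|J|<\sqrt2$, the collision phases are $\pm c+\mathbb Z$, where $0<c<1$ and $c\neq\frac12$. There is $A>0$ such that*
$$k(\pm c+b)=A/b+O\big(\log(1/|b|)\big)\tag{3.3}$$
*as $b\to0$ in a narrow complex sector around either real half-axis.*

**Proof.** We have $k=-L'/2\pi$, where $L(x)=\int V_0\,dt$.

Let $|J|>\sqrt2$, so that $r_J>1$. For real $t$, the functions $r_J,\theta_J$ are holomorphic in $J$ on a neighborhood independent of $t$, with $|r_J|\asymp1+|t|^{2/3}$. Hence $L$ is analytic in $(J,x)$. As $|J|\downarrow\sqrt2$, the parabola of phase $0$ approaches a collision, and $L(0)\to+\infty$ by Fatou's lemma. The value $L(1/2)$ stays bounded. So the zeros of $J\mapsto L(0)-L(1/2)$ form a closed discrete subset of $\mathbb R$, which we put in $\mathcal J$.

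For $0<|J|<\sqrt2$, solving $r_J=1$ in (3.1) gives the collision phases $\pm c+\mathbb Z$, with
$$2\pi c=2\arccos\frac J{\sqrt2}-\frac{(1+J^2)\sqrt{2-J^2}}3,\qquad 2\pi\frac{dc}{dJ}=-\frac{2+J-J^3}{\sqrt{2-J^2}}<0 .$$
Thus $c$ decreases from $1$ to $0$ and equals $\frac12$ at a single value $J_*<0$. We add $0$, $\pm\sqrt2$ and $J_*$ to $\mathcal J$.

Measure $t$ from the time of collision. On the parabola of phase $c+b$, the squared distance to Jupiter is an analytic function $Q(t,b)+O(|t|^3+|b|^3)$, where
$$Q=w^2(t-\alpha b)^2+\beta^2b^2 .$$
Here $w=\sqrt{3-2J}$ is the relative speed, and $\beta\ne0$ because $\dot r\neq0$ at the collision. For real $t$ and $b$ in a narrow sector, $\operatorname{Re}Q\asymp t^2+|b|^2$. The $b$-derivative of the inverse distance is therefore $\partial_bQ^{-1/2}+O\big((|t|+|b|)^{-1}\big)$. Since $\int_{\mathbb R}\partial_bQ^{-1/2}dt=-2/(wb)$, we get (3.3) at $c$ with $A=1/(\pi w)$. Oddness gives it at $-c$. ∎

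We now follow a solution leaving $\Sigma$ at $(s,E)$. We consider two situations. In the *real* one, $\mu$ and $E$ tend to zero independently. In the *complex* one, they are given by (3.2), with $(s,v,K)$ in a thin complex neighborhood of a real compact set.

Measure $\theta$ from the apocenter. Fix $\theta_1$, with the sign of $J$, so small that nearly parabolic Kepler orbits have $r>8$ up to this angle. The *phase* $x$ of the solution is the phase of the parabola that has the same $\phi$ after sweeping the angle $\theta_1$ from infinity. Bars denote the Kepler solution with the same initial $s$, $E$ and $G$.

**Lemma 3.3.** *In both situations, for $\theta$ between $0$ and $\theta_1$,*
$$|u-\bar u|+|p-\bar p|+|G-\bar G|=O\big(|\mu|(|E|+\theta^2)^{3/2}\big),\tag{3.4}$$
*and*
$$x=s+y/2+O(|E|+|\mu/E|)\pmod 1.\tag{3.5}$$
*The constants depend only on $J$.*

**Proof.** With $\theta$ as independent variable,
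$$\frac{du}{d\theta}=-\frac pG,\qquad \frac{dp}{d\theta}=Gu-\frac1G+O(\mu u^2),\qquad \frac{dG}{d\theta}=O(\mu u),\qquad \frac{dt}{d\theta}=\frac1{Gu^2},$$
and $\phi=\pi-2\pi s+\theta-t$. The Kepler solution is $\bar u=(1-e\cos\theta)/\bar G^2$ with $e^2=1+2E\bar G^2$. So $|\bar u|\asymp d:=|E|+\theta^2$. Initially $u-\bar u=O(\mu E^3)$.

As long as $|u-\bar u|\le|\bar u|/2$ and $|\operatorname{Im}\phi|<1/2$, the error terms are $O(|\mu|d)$, and Gronwall's inequality gives (3.4). It follows that
$$|t-\bar t|\le C|\mu|\int d^{-3/2}\,|d\theta|\le C|\mu/E| .$$
In the complex situation this is $O(1/N)$. There we also have $\partial_E\bar t=O(\int d^{-3}|d\theta|)=O(N^{5/3})$, so $|\operatorname{Im}\bar t|\le C|\operatorname{Im}v|$. Hence both provisional inequalities persist up to $\theta_1$.

Finally, the Kepler time from $\theta_1$ to the pericenter is $\pi y-\bar t(\theta_1)$, and it differs by $O(|E|)$ from the corresponding time on the parabola. This gives (3.5). ∎

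The next lemma will be used in Section 6. Primes refer to the following apocenter.

**Lemma 3.4.** *Let $I$ be a compact interval without collision phases, and let $\eta>0$. For small $\mu$ and $|E|$, a real solution with phase $x\in I$ either escapes after its pericenter or returns to $\Sigma$. If it escapes, then $E+\mu k(x)\ge-\eta\mu$. If it returns, then $|E'-E-\mu k(x)|\le\eta\mu$ and*
$$s'=x+y'/2+e_1,\qquad x'=x+y'+e_2\pmod 1.\tag{3.6}$$
*The errors are continuous and satisfy $|e_i|\le1+B\mu\,y'^{2/3}$, where $B$ depends only on $J$.*

**Proof.** Fix a large $r_1$. By (3.4) and continuous dependence, the solution converges to the parabola of phase $x$ while $r\le r_1$. The change of energy in this part is $\mu$ times the corresponding part of the integral $k(x)$, up to $o(\mu)$. The change before it is $O(\mu/r_1)$ by (3.4).

After it, and while $p\ge0$, the quantity $p$ decreases and $|dp/d\theta|$ is bounded below. So the angle swept is bounded, and the change of energy is again $O(\mu/r_1)$. If $p$ never vanishes, then $r\to\infty$ and the limit energy is nonnegative. Taking $r_1$ large proves the statements on energy.

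For a returning solution, the reversed solution starts at $(-s',E')$ and has phase $-x+o(1)$. Applying (3.5) to it, and to the solution starting at $(s',E')$, gives (3.6). ∎

**Proof of Proposition 3.1.** Let $P$ be the map from $\Sigma$ to the next pericenter, where we use the coordinates $(-\phi/2\pi,v)$. Consider the complex situation. By Lemma 3.3, and since $N/2$ is an integer, the phase converges to $s+v/2$. So $P$ is holomorphic on a fixed complex neighborhood of the compact set, and on bounded time intervals around the pericenter the solution converges to the parabola of that phase.

As in Lemma 3.4, estimate (3.4) controls the tail of the energy integral. The change of energy up to the pericenter is thus $\mu(k_-(s+v/2)+o(1))$, and $P$ converges uniformly to
$$(s,v)\mapsto\big(s+v/2,\ v+Kk_-(s+v/2)\big).$$
By Cauchy's estimates the derivatives converge too. The limit is a diffeomorphism, so the inverses also converge. Reversibility gives $T=RP^{-1}RP$, whose limit is $F_K$. ∎

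## 4 Normal Periodic Points and their Tangencies

In this section we carry out the construction of [4] for the Kepler map. From now on $J\notin\mathcal J$.

In the coordinates $(x_0,x_1)=(s-v/2,s+v/2)$, the orbits of $F_K$ are the solutions of
$$x_{n+1}-2x_n+x_{n-1}=Kk(x_n),\tag{4.1}$$
up to integer translation. Let $m$ be an integer and let $\xi$ satisfy
$$Kk(\xi)=m-4\xi .\tag{4.2}$$
The sequence with $x_0^*=-\xi$, $x_1^*=\xi$ and $x_{n+2}^*=x_n^*+m$ solves (4.1). It is an orbit of period two with both points on symmetry lines. Following [4], we call them *normal points*. The trace of $DF_K^2$ there is $(2+Kk'(\xi))^2-2$, so the orbit is a saddle when $\lambda=|Kk'(\xi)|$ is large.

Its unstable manifold is then close to the line $x_0=-\xi$. The proof is the anti-integrable argument of Aubry and Abramovici [2].

**Lemma 4.1.** *Suppose that $|\xi|\le2$, $\lambda\ge20$, and $|k'(\xi+\zeta)-k'(\xi)|\le\frac14|k'(\xi)|$ for complex $|\zeta|\le20/\lambda$. Then the unstable manifold contains a graph $x_0=\psi(x_1,K)$, $|x_1|<4$, with $|\psi+\xi|\le20/\lambda$. The function $\psi$ is holomorphic, with the same bound, for complex $x_1$ and for those complex $K$ at which the hypotheses hold.*

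**Proof.** Put $\zeta_n=x_n-x_n^*$, with $|\zeta_1|\le6$ given. For $n\le0$, equation (4.1) reads
$$\zeta_n=\frac{\zeta_{n+1}-2\zeta_n+\zeta_{n-1}}{Kk'(\xi)}+\zeta_n-\frac{k(x_n^*+\zeta_n)-k(x_n^*)}{k'(\xi)} .$$
Since $k'$ is even and periodic, the right side maps the ball $\sup_{n\le0}|\zeta_n|\le20/\lambda$ into itself, with Lipschitz constant $4/\lambda+1/4<1/2$. The fixed point depends holomorphically on the data and is real for real data. The same bound shows that $\limsup_{n\to-\infty}|\zeta_n|$ is at most half of itself, so it is zero. ∎

On the image of this graph, $2s=x_1+x_2$ is the following function of $x=x_1$:
$$g(x,K)=3x-\psi(x,K)+Kk(x).$$

**Lemma 4.2.** *If $g\in\mathbb Z$, $g_x=0$, $g_{xx}\ne0$ and $g_K\ne0$ at some $(x,K_1)$, then the normal orbit has a generic tangency at $K_1$.*

**Proof.** On the image curve $v=g-2x$, so $dv/dx=-2$ at this point. The curve is therefore locally a graph $s=h+\sigma(v,K)$ with $h\in\frac12\mathbb Z$. At the point we have $\sigma=\sigma_v=0$, $\sigma_{vv}\neq0$ and $\sigma_K\ne0$. Since $R$ fixes the normal points, the mirror image $s=h-\sigma(v,K)$ lies in the stable manifold. ∎

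**Proposition 4.3.** *There are a normal orbit and $K_1>0$ satisfying the conditions of Lemma 4.2, with $|\psi_x|\le1$ for $|x|\le3$ and $K$ near $K_1$. If $|J|>\sqrt2$, then $K_1$ can be taken arbitrarily large.*

**Proof.** Suppose first that $|J|<\sqrt2$. We will take $\xi$ close to the collision phase $c$, so that $g$ is close to $3x+c+Kk(x)$. This limit function has a critical point at $x$ when $K=-3/k'(x)$. The critical value is $3\nu(x)+c$, where
$$\nu=x-\frac k{k'},\qquad \nu'=\frac{kk''}{k'^2}.$$
The function $\nu$ is not locally constant, since $k$ is not affine.

*The limit tangency.* We claim that there is $\bar x$ with $k'(\bar x)<0$ and $k(\bar x)\ne0$ at which $3\nu+c$ crosses an integer $j$.

Suppose some component of $\{k'<0\}$ has an endpoint that is neither a collision phase nor a zero of $k$. Then $\nu$ is unbounded near that endpoint, and the claim follows.

Otherwise $k$ has no interval of increase. Indeed, by (3.3) the ends of a maximal one would not be collision phases, so both would be zeros of $k$. Thus $k$ decreases between consecutive collision phases, it vanishes exactly on $\frac12\mathbb Z$, and $k'<0$ elsewhere. Then $\nu$ extends continuously to $\mathbb R$ and fixes the collision phases and the zeros of $k$. In particular it is unbounded in both directions.

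The equation $3a+c\in\mathbb Z$ has three solutions modulo $1$. At most two of them are collision phases, and none is in $\frac12\mathbb Z$, because $2c\notin\mathbb Z$. For a remaining solution $a$, the function $\nu-a$ changes sign at some $\bar x$, which is neither a collision phase nor a zero of $k$. This proves the claim. We may take $\bar x\in[0,1]$, and we put $\bar K=-3/k'(\bar x)$.

*The normal orbit.* Let $K$ vary in a small complex disc around $\bar K$, and let $m\to+\infty$. Substituting $\xi=c+\zeta/m$ in (4.2) and using (3.3) gives $AK/\zeta=1+o(1)$. So there is a holomorphic solution
$$\xi=c+\frac{AK}m(1+o(1)).$$
By Cauchy's estimates in the sector, $\lambda\asymp m^2$ and $k''=O(m^3)$ near $\xi$. Lemma 4.1 applies and gives
$$|\psi+c|\asymp m^{-1},\qquad \psi_K,\ \psi_{xK}=O(m^{-1}),\qquad \psi_x,\ \psi_{xx}=O(m^{-2}).\tag{4.3}$$

*The true tangency.* Near $\bar x$, the equation $g_x=0$ defines a function $K_m(x)$ converging to $-3/k'(x)$, and $g(x,K_m(x))$ converges to $3\nu(x)+c$. Since the limit crosses $j$, there are $\bar x_m\to\bar x$ with $g=j$ and $g_x=0$ at $(\bar x_m,K_m(\bar x_m))$. There $g_K\to k(\bar x)\ne0$.

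The limit tangency may be degenerate, and here we use the displacement in (4.3). From $g_x=0$ we get $K=-3/k'(\bar x_m)+O(m^{-2})$. Then $g=j$ gives
$$3\big(\nu(\bar x_m)-\nu(\bar x)\big)=\psi+c+O(m^{-2}),$$
which has exact order $m^{-1}$. By analyticity, $|\nu(x)-\nu(\bar x)|\le|\nu'(x)|$ near $\bar x$. So $|k''(\bar x_m)|\ge\mathrm{const}/m$, and $g_{xx}=Kk''+O(m^{-2})\neq0$ for large $m$.

Now suppose that $|J|>\sqrt2$. Choose $\xi_0\in[0,1]$ with $k(\xi_0)>0$ and $k'(\xi_0)\ne0$. Let $K$ vary in a complex disc of large fixed radius around $m/k(\xi_0)$. Then (4.2) has a solution $\xi=\xi_0+O(1/m)$, with $\lambda\asymp m$. By Lemma 4.1, all derivatives of $\psi$ are $O(1/m)$.

Let $\bar x\in[0,1]$ be a maximum point of $k$, so that $k(\bar x)>0$. On a small interval $(\bar x,\bar x+\delta]$ we have $k>\frac12k(\bar x)$ and $k''\le k'<0$. For large $m$, the derivative $g_x$ is positive at $\bar x$ and negative at $\bar x+\delta$. At any zero in between, $g_{xx}\le-3+O(1/m)<0$. So the zero is unique and depends smoothly on $K$. The critical value of $g$ increases with $K$ at the rate $g_K>\frac13k(\bar x)$, and therefore passes through an integer. ∎

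## 5 Conservative Newhouse Phenomenon for All Small Masses

We now transfer the tangencies from the Kepler map to the three-body problem.

**Proof of Theorem 1.** Take the normal orbit and $K_1$ from Proposition 4.3. Theorem 2.1 gives an interval $\Delta=(K_-,K_+)$ near $K_1$ over which this orbit belongs to a stably wild basic set of $F_K$. Only a compact set avoiding the collision phases is involved.

By Proposition 3.1, the conclusions of Theorem 2.1 hold for the family $T_{N,K}$, $K\in\Delta$, for every large even $N$. Let $O_\mu$ be the continuation of the normal orbit. Both assertions of the theorem then hold for $\mu$ in
$$\Delta_N=\left(\frac{K_-}{3N^{5/3}},\ \frac{K_+}{3N^{5/3}}\right).$$
The intervals $\Delta_N$ and $\Delta_{N+2}$ overlap as soon as $(1+2/N)^{5/3}<K_+/K_-$. Their union therefore contains an interval $(0,\mu_0)$. ∎

We record three properties of $O_\mu$. It has transverse homoclinic points, since it lies in a wild basic set. It is invariant under $R$, by uniqueness of the continuation. Finally, its unstable manifold contains an arc
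$$v=x-\psi(x,K)+o(1),\qquad |x|\le2,\tag{5.1}$$
where $x$ is the phase. This holds because the backward orbits of the graph in Lemma 4.1 stay away from the collision phases.

## 6 Elliptic Islands and Oscillatory Motions

In this section we prove Theorem 2. We first produce distant homoclinic points, using reversibility and the spiralling of curves near escape familiar from Moser's book [18].

**Lemma 6.1.** *Suppose that an arc of $W^u(O_\mu)\cap\Sigma$ crosses a strip $Y_1\le y\le Y_2$, meeting its boundary only at the endpoints, and that the lifted values of $s$ at the endpoints differ by more than $1$. Then the arc meets $H_\mu$.*

**Proof.** Work in the universal cover. Reflect the arc in a symmetry line that separates its endpoints. The image lies in $W^s(O_\mu)$. The two arcs have distinct endpoints, in opposite order on the two sides of the strip. They cannot share a subarc, since by analyticity it would extend to a common endpoint. So they meet at finitely many points, one of which has odd multiplicity. Apply Lemma 2.3. ∎

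**Lemma 6.2.** *For all small $\mu$, the class $H_\mu$ is unbounded.*

**Proof.** Choose $\eta>0$ and a compact interval $I\subset(-2,2)$, of length less than $1$ and without collision phases, with two properties:

- $k\le-2\eta$ at some point of $I$;
- $I$ contains an interval $I^+$ on which $k\ge2\eta$, and at whose ends the values of $k$ differ by at least $4\eta$.

We can arrange that $\eta K\ge100$ on $\Delta$. If $|J|<\sqrt2$, then (3.3) allows $\eta$ to be arbitrarily large. If $|J|>\sqrt2$, we fix $\eta$ first and take $K_1$ large in Section 5.

Let $\mu\in\Delta_N$. Call an arc of $W^u(O_\mu)\cap\Sigma$ *flat* if its lifted phase stays in an integer translate of $I$ and runs from one end to the other, its energy oscillates by at most $\eta\mu$, and $y\ge0.9N$ on it. The last condition gives $\eta\mu y^{5/3}>20$. On the part of (5.1) over $I$, the variable $v$ oscillates by less than $3$, so $E$ oscillates by less than $3\mu/K$. This arc is flat.

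Suppose that all points of a flat arc return to $\Sigma$, and consider the image of a subarc lying over $I^+$. By Lemma 3.4, every point gains energy at least $\eta\mu$, and the energies at the two ends of the image differ by at least $\eta\mu$.

Take any two points of this image whose energies differ by at least $\eta\mu$, with $y_1<y_2$. Since $dy/dE=3y^{5/3}$,
$$y_2-y_1\ge3\eta\mu\,y_1^{5/3}>60 .$$
For large $N$ we also have $2B\mu y_2^{2/3}\le(y_2-y_1)/3$. This follows from the last display if $y_2\le2y_1$, and from $y_2-y_1>y_2/2$ otherwise. By (3.6), the lifted phases of the two points differ by at least $\frac23(y_2-y_1)-3>3$.

Applied to the ends, this shows that a subarc of the image runs over a translate of $I$. Applied within that subarc, it shows that the energy oscillates there by less than $\eta\mu$. We have found a new flat arc, whose minimum energy is higher by at least $\eta\mu$.

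Since $E<0$ on $\Sigma$, we eventually reach a flat arc containing an escaping point. By Lemma 3.4 it also contains a returning point, namely one where $k\le-2\eta$. As we move from this point to the first escaping one, the next apocenter tends to infinity. So the image crosses the strip $Y\le y\le2Y$ for every large $Y$. By (3.6), the coordinate $s$ changes by more than $1$ in the crossing, and Lemma 6.1 applies. ∎

The next lemma inserts rare excursions into a large horseshoe, as in [11, 12].

**Lemma 6.3.** *If $H_\mu$ is unbounded and $O_\mu$ belongs to a basic set of $T$ of dimension greater than $2d$, then the oscillatory points of $\Sigma$ have dimension at least $2d$.*

**Proof.** By [16] and area preservation, the basic set carries an ergodic measure whose entropy exceeds $d$ times its positive exponent. Take long typical words for this measure, and complete them by words of bounded length so that they begin and end near a point of $O_\mu$. This gives a rectangle $Q$ and $M$ disjoint compact substrips, each mapped across $Q$ by an iterate $T^n$. These branches and their inverses have a Lipschitz constant $\Lambda$ with $M\ge\Lambda^d$.

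For each $j$, take a transverse homoclinic orbit that reaches $r>j$. By the inclination lemma it gives one more strip $S_j$, mapped across $Q$ by some iterate, whose orbits reach $r>j$. Let $\Lambda_j$ be a Lipschitz constant for this branch and its inverse.

Choose $i_1<i_2<\cdots$ with $j/i_j\to0$ and $\Lambda_1\cdots\Lambda_j\le\Lambda^{i_j/j}$. Consider the two-sided itineraries with $S_j$ at the places $\pm i_j$ and any of the $M$ strips elsewhere. Each is realized by a point of $Q$, and this point is oscillatory.

Give two itineraries the distance $\Lambda^{-i}$ if they first differ at a place $\pm i$. The imposed places have density zero, so the space of itineraries has dimension $2\log M/\log\Lambda\ge2d$. The corresponding points are at distance at least $\Lambda^{-i(1+o(1))}$. So the map from points to itineraries is Hölder with every exponent less than $1$, and the lemma follows. ∎

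**Proof of Theorem 2.** The first assertion is Lemma 6.2. For the others it suffices to work in one interval $\Delta_N$, where generic tangencies are dense.

By Theorem 2.2(2), for each $d<1$ the hypotheses of Lemma 6.3 hold on an open and dense set. On a residual set the oscillatory points of $\Sigma$ therefore have dimension $2$, and their orbits fill a set of dimension $3$.

Let $D$ be a ball from a countable basis of the phase space. Let $\mathcal U_D$ be the open set of $\mu$ for which a transverse homoclinic orbit of $O_\mu$ meets $D$. Near any parameter in $\mathcal U_D$ there is a continuous family of saddles meeting $D$ and homoclinically related to $O_\mu$. Their invariant manifolds accumulate on those of $O_\mu$, with derivatives in the point and the parameter. So these saddles also have generic tangencies for a dense set of nearby parameters.

By Theorem 2.2(1), a generic elliptic orbit meets $D$ for an open and dense subset of $\mathcal U_D$. Removing the countably many nowhere dense exceptional sets gives $\mathcal R$. ∎

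## 7 Close Encounters

In this section $|J|<\sqrt2$. For $\mu=0$, a solution leaves Jupiter with relative speed $w=\sqrt{3-2J}$ and is determined by its direction $\omega$. We call it an *ejection solution*. Measuring $\omega$ from the velocity of Jupiter, we have $\dot r=w\sin\omega$ and $E=1+w\cos\omega-J$. Since $|J-1|<w$, the elliptic ejection solutions with $\dot r>0$ are parametrized by $y$ in a half-line.

**Lemma 7.1.** *Transverse collision arcs are dense in $X_J$. This remains true if finitely many directions of departure and arrival are forbidden.*

**Proof.** For the ejection solution with parameter $y$, consider the difference in longitude between Jupiter and the comet at its later crossings of the unit circle. Divided by $2\pi$, these differences are, modulo $1$,
$$ny+\vartheta(y)\quad\text{and}\quad ny,\qquad n\ge1 .$$
Here $\vartheta$ accounts for the time and the angle spent inside the circle, and it is analytic and bounded. None of these functions is constant, so a later collision occurs for only countably many $y$.

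Given a point of $X_J$, choose an irrational $y_0$ close to its value of $y$, with no later collision. This ejection solution is dense in its invariant torus, so it passes close to the given point within some number $n_0$ of revolutions. Take $n_0>|\vartheta'|$ near $y_0$. On a small open interval around $y_0$, all ejection solutions pass close to the point, with no collision during $n_0$ revolutions.

Take the first crossing at which some solution of this interval collides. It exists because the interval contains rationals. The resulting arc is transverse, since $n>|\vartheta'|$. Forbidden directions exclude only finitely many values of $y$, which the interval can avoid. ∎

Fix a sequence $\mu\to0$. We say that a compact curve of states of the problem $\mu=0$ is *approximated* if $W^u(O_\mu)$ contains arcs that follow it from one end to the other, with uniform error tending to zero. This property passes to subcurves, and to images under the Kepler flow away from the primaries. The next lemma is a topological form of the scattering argument behind second species solutions [5].

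**Lemma 7.2.** *Suppose that an approximated curve contains a solution which hits Jupiter with direction $\omega_-$, and that the miss distance has a simple zero there. Then every compact interval of ejection solutions, with directions not parallel to $\omega_-$, is approximated. The new arcs are forward images of subarcs that shrink to the colliding solution.*

**Proof.** In nonrotating axes centered at Jupiter, the position $z$ of the comet satisfies
$$\ddot z=-\mu z/|z|^3+O(|z|).$$
Let $\ell=z\times\dot z$, so that $\dot\ell=O(|z|^2)$. By a diagonal argument there are radii $\rho\to0$, with $\mu/\rho^2\to0$, and subarcs with the following properties. Their solutions enter the disc $|z|\le\rho$ with speed $w+o(1)$ and direction $\omega_-+o(1)$, and the entering value of $\ell$ runs from $-\rho^2$ to $\rho^2$.

In the disc, Jacobi's integral gives $|\dot z|^2-2\mu/|z|=w^2+o(1)$. Hence $\frac{d^2}{dt^2}|z|^2\ge w^2$. Each solution has a single closest approach, at a time $O(|z|)$ away from any of its other points in the disc. The value $\ell_0$ of $\ell$ at the closest approach therefore satisfies $\ell_0=\ell+O(|z|^3)$.

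This formula shows that $\ell_0$ is continuous along the subarc, with value $0$ at collisions, and that it covers $[-\rho^2/2,\rho^2/2]$. So on a further subarc, $\ell_0/\mu$ runs through any prescribed compact interval not containing $0$.

Divide lengths and times by $\mu$. On bounded time intervals these solutions converge to Kepler hyperbolas, whose deflection angle is $2\arctan\big(\mu/(w\ell_0)\big)$. In the region $|z|\ge r_1\mu$, the attraction of Jupiter changes the velocity by only $O(1/r_1)$, and $r_1$ is arbitrary. So the outgoing solutions converge to the ejection solutions with this deflection. The deflection takes every value in $(-\pi,\pi)\setminus\{0\}$. ∎

**Proof of Theorem 3.** By (5.1) and Lemma 3.3, the family of incoming parabolas is approximated. The parabola of phase $-c$ hits Jupiter before its pericenter, and the miss distance has a simple zero there.

By Lemma 7.1 we may add one arc at the beginning of the given chain, so that the first departure is not parallel to the arrival of this parabola. We then apply Lemma 7.2 once for each arc. This gives arcs of $W^u(O_\mu)$ whose solutions follow the chain with error tending to zero.

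At the last collision we apply Lemma 7.2 to the ejection solutions with $\dot r>0$ and $Y/2\le y\le3Y$. For large $Y$, none of them has a forbidden direction. They reach $\Sigma$ without another encounter, along a curve $s=y/2+O(1)$. For small $\mu$, the approximating arc therefore contains a subarc as in Lemma 6.1, for the strip $Y\le y\le2Y$. It meets $H_\mu$ at a point whose past has followed the chain. Since the sequence $\mu\to0$ was arbitrary, this holds for all small $\mu$.

By Lemma 7.1, finitely many transverse arcs come within $\varepsilon/2$ of every point of $Z$. Each of them is a chain, so $Z$ lies within $\varepsilon$ of $H_\mu$ for small $\mu$.

Finally, let $\mu\in\mathcal R$. By Theorem 2, generic elliptic orbits approximate every finite orbit segment in $H_\mu$, so they have both properties as well. These orbits persist under small changes of $\mu$. The properties therefore hold on an open and dense set. ∎
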